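# On the Lee–Yang Circle: Deterministic Subexponential Approximation of the Ferromagnetic Ising Model at Zero Field

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a deterministic algorithm that approximates the partition function of the ferromagnetic Ising model on any $n$-vertex graph, at any temperature and at zero external field. It has relative error $\exp(-n^{c})$ and runs in time $\exp(O(n^{1-c}))$, where $c>0$ is an absolute constant. Zero field is the point where Lee–Yang zeros can reach the positive real axis, and the methods of Barvinok and Weitz need exponential time there. To our knowledge, no deterministic $2^{o(n)}$-time approximation was known, even on graphs of bounded degree.

The algorithm pins edges of the random cluster model in blocks. A weak external field supplies a computable product measure for each block. We show that the true law of the block is the image of this measure under a random monotone map with a description of sublinear length. Exhaustive search over such descriptions then replaces the sum over the block by a much shorter positive sum.

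## 1 Introduction

A deterministic approximation scheme for a partition function $Z$ returns a number within a factor $1\pm\varepsilon$ of $Z$. It is an FPTAS if its running time is polynomial in the input size and $1/\varepsilon$. Most known FPTASes come from one of two methods. Barvinok's method [Bar16, PR17] truncates the Taylor series of $\log Z$ inside a zero-free region. Weitz's method [Wei06] writes $Z$ as a product of ratios and evaluates each ratio on a truncated self-avoiding walk tree.

The ferromagnetic Ising model is a basic test for both. Given a graph $G=(V,E)$, edge activities $\beta_e\ge1$ and external fields $\lambda_v$, its partition function is
$$Z_G(\beta,\lambda)=\sum_{S\subseteq V}\ \prod_{e\notin\partial S}\beta_e\prod_{v\in S}\lambda_v ,$$
where $\partial S$ is the set of edges with exactly one end in $S$. The case $\lambda\equiv1$ is called *zero field*. Jerrum and Sinclair [JS93] gave a randomized polynomial-time scheme for all $\lambda_v\in(0,1]$, zero field included. Faster randomized algorithms have followed, most recently [FGZ26].

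The deterministic theory stops short of zero field. The Lee–Yang theorem [LY52] excludes zeros with all $|\lambda_v|<1$. Liu, Sinclair and Srivastava [LSS19a] turned this into an FPTAS on bounded-degree graphs for fixed $|\lambda|\ne1$. Shao and Shi [SS25] obtained a Weitz-type FPTAS in the same region by approximating edge-deletion ratios, which they identified with marginals of the random cluster model. At $\lambda=1-h$, both algorithms expand to order about $(\log n)/h$. To imitate zero field one needs $h\approx\varepsilon/n$, and then they are no faster than summing over all $S$.

Deterministic results at zero field therefore restrict the instance. They cover the tree-uniqueness regime [LSS19b, YZ26], low temperatures on expanders [JKP20], and dense couplings under a spectral condition [Yi26]. Even the uniqueness threshold itself is listed as open in [Mia26]. At non-real points of the unit circle where zeros are dense, approximation is #P-hard [BGPR22]. This leaves a basic question: *at zero field, can a deterministic algorithm beat exponential time?* We show that it can.

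### Our contributions

**Theorem 1.** *Let $c=10^{-5}$. There is a deterministic algorithm that, given an $n$-vertex graph $G$ and rational parameters $\beta_e\ge1$ and $\lambda_v\in(0,1]$, outputs $\hat Z$ with*
$$|\hat Z-Z_G(\beta,\lambda)|\le e^{-n^c}\,Z_G(\beta,\lambda).$$
*Its running time is $\exp(O(n^{1-c}))$ times a polynomial in the input length.*

There is no assumption on the degrees, the temperature or the geometry of $G$. Exact evaluation needs time $2^{\Omega(n)}$ under the counting exponential time hypothesis [DHM+14]. Theorem 1 is not an FPTAS, and the existence of an FPTAS at zero field remains open. The constant $c$ is tiny, and we have not tried to optimize it.

The main work concerns *sparse instances*, which are subcubic graphs with bounded activities (see Section 2.1).

**Theorem 2.** *The zero-field partition function of a sparse instance of size $m$ can be approximated deterministically, with relative error $\exp(-m^{0.001})$, in time $\exp(O(m^{0.999}\log m))$.*

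The algorithm pins the edges of the random cluster model in blocks of size $b$, a small power of $m$. Summing over a block takes $2^b$ terms. We replace this sum by a positive combination of $2^{O(\sqrt b)}$ terms, using three ingredients.

First, in a weak field the Lee–Yang theorem lets us compute marginals. These define a product measure $\nu$ that dominates the zero-field law of the block.

Second, we show that the zero-field law is the law of $F(\xi)$, where $\xi\sim\nu$ and $F$ is a random map. With overwhelming probability $F$ is monotone, satisfies $F(\xi)\le\xi$, and has a description of length $m^{1-\Omega(1)}$. The first two properties make the density of the block a mixture of bounded functions. The third lets us find, by exhaustive search, one small sample set that integrates all of these functions.

Third, both steps need the number of open edges to be concentrated. We enforce this with a computable potential, and discard the branches where it fails.

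Several ideas come from earlier work. Fooling a computation block by block, because its restrictions have short descriptions, is the idea of Impagliazzo, Meka and Zuckerman [IMZ12]. Their tests are bounded, whereas partition functions vary by exponential factors; the monotone map is our way across this gap. The two-arm estimate in Lemma 8 is the argument of Aizenman, Kesten and Newman [AKN87], in the form given in [GGR88]. The mixing bound in Lemma 6 combines the paths of [JS93], the local-to-global argument of [CFJ+25] and the lifting of [GJ18, FGW23]. We prove it only because we need polynomial dependence on the field. The random pinning in Section 5 is in the spirit of the pinning lemma [Mon08], and the contraction in Section 6 follows [BK96].

### Organization

Section 2 collects the models and tools. Section 3 proves rapid mixing in a weak field, and Section 4 constructs the map $F$. Section 5 gives the algorithm and proves Theorem 2. Section 6 reduces general graphs to sparse instances.

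## 2 Preliminaries

We count arithmetic operations, including $\exp$ and $\log$. Polynomially many bits of precision suffice throughout. Implied constants are absolute, and instances are assumed large, since small ones can be solved exactly.

### 2.1 Random cluster model

A *sparse instance of size $m$* is a graph of maximum degree 3 with at most $m$ vertices and at most $m$ edges. Each edge is either *free*, with $\beta_e\in[2,5]$, or *rigid*, meaning that it forces its ends to have equal spins.

A configuration $\omega$ is a set of free edges, called *open*. Its *clusters* are the components formed by the open and rigid edges. For $h\in[0,1/2]$ put
$$W_h(\omega)=\prod_{e\in\omega}(\beta_e-1)\prod_{\text{clusters }C}\bigl(1+(1-h)^{|C|}\bigr).$$
The sum of $W_h$ is the Ising partition function with uniform field $\lambda=1-h$. Since $2/(1+\lambda^k)\le\lambda^{-k/2}$,
$$W_h\le W_0\le e^{hm}W_h. \tag{1}$$

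A *pinning* $\sigma$ fixes some free edges to be open or closed. Let $Z_h(\sigma)$ be the total weight of the configurations consistent with $\sigma$, and let $\mu_h^\sigma$ be the corresponding probability measure. We write $Z$ for $Z_0$. Up to a known factor, pinning an edge open makes it rigid, and pinning it closed deletes it.

Given all other edges, a free edge $e$ is open with odds $\beta_e-1$ if its ends are connected. If its ends lie in different clusters $C$ and $C'$, the odds are
$$\tfrac12(\beta_e-1)(1+\vartheta_C\vartheta_{C'}),\qquad \vartheta_C=\frac{1-\lambda^{|C|}}{1+\lambda^{|C|}}.$$
The conditional probability $p$ therefore lies in $[1/3,4/5]$ and increases with the other edges and with $h$. At $h=0$ it depends only on whether the ends of $e$ are connected.

In the *heat-bath dynamics*, every unpinned edge has a Poisson clock of rate 1. At each ring we draw a uniform $U\in[0,1]$ and make the edge open exactly when $U\ge1-p$. The trajectory is monotone in the initial state, in the uniforms and in $h$. In particular, $\mu_h^\sigma$ is positively associated, and it increases stochastically with $h$ and with the pinned values.

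**Fact 3** ([GJ09] for $h=0$, [FGW23] in general). *Delete the edges pinned closed. Put $t_e=(\beta_e-1)/(\beta_e+1)$ on unpinned free edges and $t_e=1$ on the other edges. Let $\theta=h/(2-h)$. Draw an edge set $\eta$ from*
$$\pi(\eta)\propto\theta^{\#\{\text{vertices of odd degree in }\eta\}}\prod_{e\in\eta}t_e ,$$
*and let $\zeta$ contain each edge independently with probability $t_e$. Then, on the unpinned free edges, $\eta\cup\zeta$ has law $\mu_h^\sigma$.*

### 2.2 Two algorithmic tools

The first tool is a crude form of the algorithms in [LSS19a, SS25], with the dependence on the field made explicit.

**Lemma 4.** *For $h\in[1/m,1/2]$ and $T\ge\log m$, we can compute $Z_h(\sigma)$ with relative error $e^{-T}$ in time $m^{O(T/h)}$. The same holds if every $\beta_e-1$ is multiplied by a common positive number.*

*Proof.* As a function of $\lambda$, the partition function is a polynomial of degree at most $m$. By the Lee–Yang theorem it has no zeros with $|\lambda|<1$. Truncating the Taylor series of its logarithm at order $k$ gives error at most $m(1-h)^k/h$ at $\lambda=1-h$. The first $k$ coefficients are found by listing the sets $S$ with $|S|\le k$. Take $k=O(T/h)$. ∎

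The second tool is the regret bound for multiplicative weights [AHK12], applied to the experts $\pm\psi_i$.

**Lemma 5.** *Let $\psi_1,\dots,\psi_L$ be real functions on a set. Suppose that for every $a\in\mathbb R^L$ with $\|a\|_1\le1$ we can find a point $x$ with $\sum_ia_i\psi_i(x)\le\delta$ and $\max_i|\psi_i(x)|\le M$. Then $O(M^2\delta^{-2}\log 2L)$ such calls produce a list of that many points, on which every $\psi_i$ has average at most $2\delta$ in absolute value.*

### 2.3 Parameters

In Sections 4 and 5 we increase $m$ so that $m=u^{1000}$ for an integer $u$. We use the following parameters.

| Role | Values |
|---|---|
| Block size and tail exponent | $b=u^2,\quad K=u^3$ |
| Weak fields | $h_1=u^{-6},\quad h_2=u^{-854}$ |
| Tilts | $\gamma_1=u^{-3},\quad\gamma_2=u^{-427}$ |
| Time window and cluster scale | $\alpha=u^{-213},\quad s=u^{143}$ |
| Fluctuation scale | $D=3u^{-426}m$ |

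## 3 Mixing in a weak field

**Lemma 6.** *Let $h\in(0,1/2]$ and $T\ge\log m$. From any initial state, the heat-bath dynamics for $\mu_h^\sigma$ is within total variation distance $e^{-T}$ of equilibrium after time $O(h^{-10}T)$.*

*Proof.* We first prove a log-Sobolev inequality for the measure $\pi$ of Fact 3. Given any other edges, each edge takes each value with probability at least $\kappa=\theta^2/4$ under $\pi$. Write $\nabla_gf(X)=f(X\oplus g)-f(X)$. Let $\pi'$ be $\pi$ conditioned on the edges outside a set $A$. We claim that, for $f\ge0$,
$$\sum_{e\in A}\operatorname{Ent}_{\pi'}\bigl(\pi'(f^2\mid X_e)\bigr)\le O(\theta^{-10})\sum_{g\in A}\pi'\bigl((\nabla_gf)^2\bigr). \tag{2}$$

For $e\in X\oplus Y$, let $P=P(X\oplus Y,e)$ be the maximal trail through $e$ whose inner vertices have degree 2 in $X\oplus Y$. These trails partition $X\oplus Y$. Fix an order of traversal for each trail.

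A vertex of odd degree in $P$ has degree 1 or 3 in $X\oplus Y$, so it is odd in exactly one of $X$ and $Y$. Hence the involution $(X,Y)\mapsto(X\oplus P,Y\oplus P)$ preserves $\pi'(X)\pi'(Y)$. It follows that, if $X$ and $Y$ are drawn independently given $X_e=0$ and $Y_e=1$, then $(X,X\oplus P)$ couples these two conditional laws.

On any two-point space, $\operatorname{Ent}(\phi^2)\le\frac12(\phi(1)-\phi(0))^2$ [DS96]. Apply this with $\phi=\pi'(f^2\mid X_e)^{1/2}$ and use Minkowski's inequality. The term for $e$ in (2) is then at most
$$\kappa^{-1}\sum_{X_e=0,\,Y_e=1}\pi'(X)\pi'(Y)\bigl(f(X)-f(X\oplus P)\bigr)^2 .$$

For $g\in P$, let $Q_g$ be the part of $P$ before $g$. By Cauchy–Schwarz, the square is at most $|P|\sum_{g\in P}\bigl(\nabla_gf(X\oplus Q_g)\bigr)^2$. For fixed $g$, the map $(X,Y)\mapsto(X',Y')=(X\oplus Q_g,Y\oplus Q_g)$ is injective. It changes the product weight by a factor of at most $\theta^{-4}$, because $Q_g$ has at most two vertices of odd degree. There are at most $|P|$ choices of $e$. So the left side of (2) is at most
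$$\kappa^{-1}\theta^{-4}\sum_{g\in A}\sum_{X'}\pi'(X')\bigl(\nabla_gf(X')\bigr)^2\;\mathbb E_{Y'\sim\pi'}\,|P(X'\oplus Y',g)|^2,$$
where the trail is empty if $g\notin X'\oplus Y'$.

Fix $X'$, and reveal $Y'$ along the trail in one direction from $g$. If the current vertex has an unrevealed edge of $A$, then its degree in $X'\oplus Y'$ is odd with conditional probability at least $\kappa$, and the trail ends. If it has none, the trail ends or closes up. The length in each direction thus has a geometric tail, and the expectation above is $O(\kappa^{-2})$. This proves (2).

Now reveal the edges in uniformly random order and apply the chain rule for entropy. When $k$ edges remain, the next one is uniform among them, and a given edge remains with probability $k/|E|$. Summing (2) over $k$ gives
$$\operatorname{Ent}_\pi(f^2)\le O(\theta^{-10})\sum_g\pi\bigl((\nabla_gf)^2\bigr).$$

Tensorize with the independent variables $\zeta_e$, and apply the result to functions of $\eta\cup\zeta$. Changing $\eta_g$ or $\zeta_g$ changes the union at most at $g$. By Fact 3, the same inequality holds for $\mu_h^\sigma$, with the sum over unpinned free edges. That sum is within a constant factor of the heat-bath Dirichlet form.

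Relative entropy therefore decays at rate $\Omega(h^{10})$ [DS96]. It starts at $O(m)$, and Pinsker's inequality completes the proof. ∎

## 4 Short programs for a block of edges

### 4.1 Programs

A *program of size $d$* consists of a multigraph with at most $d$ edges, each storing a bit that is initially 0, and a list of at most $d$ instructions. Its input is $\xi\in\{0,1\}^b$. There are two kinds of instruction:

1. Copy the bit of one edge to another edge.
2. For a specified edge $g$, index $j$ and table $\mathsf T:\{0,1\}^2\to\{0,1\}$, replace the bit of $g$ by $\mathsf T(\xi_j,y)$. Here $y$ records whether the other edges now holding 1 connect the ends of $g$.

The output is read from $b$ designated edges.

Call a map $F:\{0,1\}^b\to\{0,1\}^b$ *admissible* if it is monotone, satisfies $F(\xi)\le\xi$, and is computed by a program of size at most $m/u$. All admissible maps can be listed in time $\exp(O((m/u)\log m))$.

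**Proposition 7.** *Let $\mu=\mu_0^\sigma$, and suppose that for some number $\hat N$,*
$$\mu\bigl(\,\bigl||\omega|-\hat N\bigr|>D\,\bigr)\le e^{-K}. \tag{3}$$
*Let $B=(e_1,\dots,e_b)$ be distinct unpinned free edges. Let $\nu$ be a product measure on $\{0,1\}^b$ whose means satisfy*
$$\mu_{h_1}^\sigma(e_j\text{ open}\mid e_1,\dots,e_{j-1}\text{ open})+1/m\ \le\ \nu_j\ \le\ 5/6 . \tag{4}$$
*Then there is a random map $F$ with the following properties.*

1. *If $\xi\sim\nu$ is independent of $F$, then $F(\xi)$ has the law $\mu_B$ of $B$ under $\mu$.*
2. *$F$ is admissible with probability at least $1-e^{-K/2}$.*

The map $F$ is used only in the analysis. The algorithm never samples it.

### 4.2 Few edges depend on distant connections

The next lemma will show that, in a short time window, most updates need not be recorded in the program.

**Lemma 8.** *Let $\omega\sim\mu_0^\sigma$. Let $I$ be independent of $\omega$ and contain each unpinned free edge independently with probability at most $\alpha$. Call a cluster of $\omega\setminus I$ large if it has at least $s$ vertices, and small otherwise. Let $Y$ count the edges of $I$ that either join two distinct large clusters, or touch a small cluster that is touched by another edge of $I$. Then $Y=O(\alpha m/u^{70})$, except with probability $O(e^{-K})$.*

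*Proof.* Let $A$ be the number of unpinned free edges joining two distinct large clusters of $\omega\setminus I$. We first bound $A$.

Represent $\omega$ as $\eta\cup\zeta$ by Fact 3, and condition on $\eta$ and $I$. The set $E'$ of unpinned free edges outside $\eta\cup I$ then carries independent percolation with parameters $t_e\ge1/3$. For a vertex set $X$, put $S(X)=\sum(\zeta_e-t_e)$, where the sum is over the $\ell(X)$ edges of $E'$ that touch a cluster meeting $X$.

Exploring these clusters shows that $S(X)$ is the value, at step $\ell(X)$, of a martingale with increments bounded by 1. Apply Azuma's inequality and a union bound over $X$ and the step. Except with probability $e^{-K}$,
$$|S(X)|=O\bigl(\sqrt{\ell(X)\,|X|\,K}\bigr)\quad\text{for every }X .$$

Let $X$ contain one vertex from each large cluster, so $|X|\le m/s$. An edge of $E'$ joining two large clusters is closed. It is counted once in $S(X)$ and twice in $\sum_{x\in X}S(\{x\})$, while every other edge is counted equally often in both. The sum of $t_e$ over these joining edges is therefore
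$$S(X)-\sum_{x\in X}S(\{x\})=O\bigl(m\sqrt{K/s}\bigr),$$
by Cauchy–Schwarz and $\sum_x\ell(\{x\})\le2m$. Also $|I|\le2\alpha m$, except with probability $e^{-K}$. Hence $A=O(m/u^{70})$, except with probability $2e^{-K}$.

Now condition instead on the configuration $\omega\setminus I$, which determines $A$. Let $g$ be closed in this configuration. Condition further on the values of $\omega$ and the membership in $I$ of all other edges. Then $g\in I$ with probability at most $5\alpha$, because $g$ is closed in $\omega$ with conditional probability at least $1/5$. So $I$ is stochastically dominated by an independent subset of density $5\alpha$.

For fixed $\omega\setminus I$, the count $Y$ increases with $I$, and one edge changes it by at most 3. A small cluster touches at most $3s$ edges. For the dominating subset, the mean of $Y$ is thus at most $5\alpha A+O(s\alpha^2m)$. By McDiarmid's inequality, $Y$ exceeds this by $O(\sqrt{mK})$ at most, except with probability $e^{-K}$. Each of the three terms is $O(\alpha m/u^{70})$. ∎

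### 4.3 Proof of Proposition 7

**Construction.** We use $b$ independent stages. Each has duration $\tau=O(h_1^{-10}K)=O(u^{63})$, a multiple of $\alpha$ large enough for Lemma 6 with $T=2K$. In stage $j$, clocks run on all unpinned free edges except $e_1,\dots,e_{j-1}$.

For stage $j$, consider an auxiliary chain with field $h_1$ that starts with all unpinned free edges open. Let $\mathcal A_j$ be the event that it ends with $e_j$ open, and let $a_j$ be the probability of $\mathcal A_j$ given the clocks. Let $a_j^*$ be the conditional probability on the left of (4).

By monotonicity, $a_j\ge a_j^*$ for every realization of the clocks. By Lemma 6, $\mathbb Ea_j\le a_j^*+e^{-2K}$. Markov's inequality and (4) give $a_j\le\nu_j$, except with probability $me^{-2K}$.

Given the clocks, let $\mathbb P$ be the product law of the uniforms of stage $j$. If $a_j\le\nu_j$, define
$$\mathbb P^0=\mathbb P(\,\cdot\mid\mathcal A_j^c),\qquad \mathbb P^1=\bigl(\mathbb P-(1-\nu_j)\mathbb P^0\bigr)/\nu_j .$$
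Both are probability measures. Since $\mathcal A_j$ is increasing in the uniforms, $\mathbb P^0$ has a decreasing density and $\mathbb P^1$ has an increasing density with respect to $\mathbb P$. Harris's inequality and Strassen's theorem give a coupling $U_j^0\le U_j^1$ of these two laws. If $a_j>\nu_j$, take $U_j^0=U_j^1\sim\mathbb P$.

Draw one initial state from $\mu$. For each $\xi\in\{0,1\}^b$, run the *zero-field* dynamics from this state, using the uniforms $U_j^{\xi_j}$ in stage $j$. Call the trajectory $\omega^\xi$, and let $F(\xi)$ be its final restriction to $B$.

**The law of $F(\xi)$.** If $\xi\sim\nu$, then $U_j^{\xi_j}$ has law $\mathbb P$ given the clocks. So $\omega^\xi$ is an ordinary heat-bath process in which some edges stop being updated. At each fixed time its state has law $\mu$ and is independent of the future clocks. This proves the first property.

**Monotonicity.** The trajectory $\omega^\xi$ increases with $\xi$, so $F$ is monotone. During stage $j$ it lies below the auxiliary chain run with the same uniforms. If $a_j\le\nu_j$ and $\xi_j=0$, the auxiliary chain ends with $e_j$ closed. Then $e_j$ is closed in $\omega^\xi$ too, and it is never updated again. Hence $F(\xi)\le\xi$ whenever all $a_j\le\nu_j$.

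**Typical windows.** Divide time into $b\tau/\alpha$ windows of length $\alpha$. Say that an edge *disagrees* at some time if it differs in $\omega^{\mathbf 0}$ and $\omega^{\mathbf 1}$. An edge that does not disagree has the same value in every $\omega^\xi$.

Both $\nu(\mathbf 0)$ and $\nu(\mathbf 1)$ are at least $6^{-b}$. So an event concerning the clocks and one of $\omega^{\mathbf 0},\omega^{\mathbf 1}$ is at most $6^b$ times as likely as the same event for the stationary process. We may therefore assume that the following hold in every window.

1. At most $2D$ edges disagree at either end of the window. This follows from (3) and $\omega^{\mathbf 0}\le\omega^{\mathbf 1}$.
2. At most $2\alpha^2m$ edges ring more than once, and no edge rings more than $K$ times. These are Chernoff and Poisson tail bounds.
3. The bound of Lemma 8 holds, where $\omega$ is the state of $\omega^{\mathbf 0}$ at the start of the window and $I$ is the set of edges that ring.

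The total failure probability, including the events $a_j>\nu_j$, is at most $6^bm^{O(1)}e^{-K}\le e^{-K/2}$.

**The program.** Fix a window, with $\omega$ and $I$ as in item 3. Let $T$ consist of the edges that disagree at either end of the window or ring more than once. Form a multigraph $H$ whose vertices are the clusters of $\omega\setminus I$ and whose edge set is $I\cup T$. Throughout the window, every $\omega^\xi$ is the union of $\omega\setminus I$ with a subset of $I\cup T$.

Let $R$ consist of $T$ and all edges of $H$ that lie on a cycle of length at least two. An update of $g\in R$ depends only on $\xi_j$ and on whether the other open edges connect the ends of $g$. If $g$ is not a loop of $H$, a connecting path in $H$ forms a cycle with $g$, so it lies in $R$. Thus instructions of the second kind, on the multigraph $R$, reproduce all updates of edges in $R$.

At the start of the window, an edge of $R$ either has a value independent of $\xi$, or it disagrees. In the latter case it belongs to the set $T$ of the previous window, and its bit can be copied. The same alternative applies to the outputs. So $F$ is computed by a program whose multigraph is the disjoint union of the multigraphs $R$, together with $b$ output edges.

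It remains to bound $|R|$. An edge of $R\setminus T$ joins two distinct clusters, and each of them touches another edge of $I\cup T$. So it is either counted by $Y$, or it touches a small cluster that is touched by $T$. Hence
$$|R|\le Y+(6s+1)|T|=O\bigl(\alpha m/u^{70}+sD+s\alpha^2m\bigr)=O(\alpha m/u^{70}).$$
Each edge of $R$ needs at most $K+1$ instructions. The whole program has size
$$O\bigl(K\cdot(b\tau/\alpha)\cdot\alpha m/u^{70}\bigr)=O(m/u^2),$$
which is at most $m/u$. ∎

### 4.4 Bounded densities

For a map $F$, let $\phi_F(x)=\nu(F^{-1}(x))/\nu(x)$. This is the density of $F(\xi)$ with respect to $\nu$.

**Lemma 9.** *If $F$ is admissible, then $\phi_F(x)\le\phi_F(\mathbf 0)$ for every $x$.*

*Proof.* Suppose $F(\xi)=x$. Then $\xi\ge x$, and $\xi'=\xi-x$ satisfies $\nu(\xi)/\nu(x)=\nu(\xi')/\nu(\mathbf 0)$. Moreover $F(\xi')\le\xi'$ and $F(\xi')\le F(\xi)=x$. Since $\xi'$ and $x$ have disjoint supports, $F(\xi')=\mathbf 0$. The map $\xi\mapsto\xi'$ is injective, so summing over $\xi$ gives the claim. ∎

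## 5 The algorithm on sparse instances

### 5.1 A potential that enforces concentration

Let $P$ contain each free edge independently with probability $1/u$. Then
$$Z=\sum_P\Pr(P)\sum_{x\in\{0,1\}^P}Z(P,x),$$
where $(P,x)$ denotes the pinning of $P$ to $x$. We call these pinnings *roots*. For a root, set $\hat N=u|x|$. For every pinning $\sigma$ extending that root, define
$$\Phi(\sigma)=\sum_{\gamma\in\{\pm\gamma_1,\pm\gamma_2\}}\ \sum_{\omega\text{ consistent with }\sigma}W_{h_2}(\omega)\exp\bigl(\gamma(|\omega|-\hat N)-\gamma^2um\bigr).$$
The potential $\Phi$ is additive when further edges are pinned, and Lemma 4 approximates it.

For fixed $\omega$, the difference $|\omega|-u|\omega\cap P|$ is a sum of at most $m$ independent centered terms. Each has absolute value at most $u$ and variance at most $u$. As $|\gamma|u\le1$, its exponential moment at $\gamma$ is at most $e^{\gamma^2um}$. By (1),
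$$\sum_P\Pr(P)\sum_x\Phi(P,x)\le4Z. \tag{5}$$

We *discard* $\sigma$ if the ratio $\Phi(\sigma)/Z_{h_2}(\sigma)$, computed to within a factor 2, exceeds $e^{2h_2m}$. Otherwise we *keep* it.

**Lemma 10.** *If $\sigma$ is discarded, then $Z(\sigma)\le2e^{-h_2m}\Phi(\sigma)$. If $\sigma$ is kept, then $\mu=\mu_0^\sigma$ satisfies (3), and*
$$\log\mu\bigl(e^{\gamma(|\omega|-\hat N)}\bigr)\le2\gamma^2um\qquad\text{for }\gamma\in\{\pm\gamma_1,\pm\gamma_2\}. \tag{6}$$

*Proof.* The first claim follows from (1). If $\sigma$ is kept, then (1) bounds the exponential moment by
$$e^{h_2m+\gamma^2um}\,\Phi(\sigma)/Z(\sigma)\le2e^{3h_2m+\gamma^2um}.$$
This gives (6), because $\gamma^2u\ge uh_2$. Finally, $D=3\gamma_2um$, so Markov's inequality bounds the probability in (3) by $2e^{-\gamma_2^2um}\le e^{-K}$. ∎

### 5.2 Choosing blocks

**Lemma 11.** *Suppose $\sigma$ is kept and leaves at least $m/u$ free edges unpinned. Using polynomially many calls to Lemma 4, we can find at most $m$ blocks $B$, each with a product measure $\nu$ satisfying (4). At least two thirds of them are good, meaning that*
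$$\mu_B(\mathbf 0)/\nu(\mathbf 0)\le\Lambda:=e^{C_0u}$$
*for an absolute constant $C_0$.*

*Proof.* Let $r=m/u^5$. We choose edges $e_1,\dots,e_r$ greedily. At step $k$, let $\mu^+$ and $\mu^-$ be $\mu_{h_1}^\sigma$ conditioned on $e_1,\dots,e_{k-1}$ being all open and all closed, respectively. Compute their edge marginals to within $1/m$. Choose a remaining edge $e_k$ that minimizes the computed gap $\mu^+(e)-\mu^-(e)$, and choose
$$\nu_k\in[\mu^+(e_k)+1/m,\ \mu^+(e_k)+3/m].$$

By (1), we have $\mu^\pm\le5^re^{h_1m}\mu=e^{O(m/u^5)}\mu$. Jensen's inequality and (6) with $\pm\gamma_1$ show that $|\omega|$ has mean $\hat N+O(m/u^2)$ under both measures. The gaps of the remaining edges therefore sum to $O(m/u^2)$. At least $m/(2u)$ edges remain, so $\nu_k-\mu^-(e_k)=O(1/u)$.

Multiplying over $k$, and using (1) with $h_1m=r/u$, gives
$$\mu(e_1,\dots,e_r\text{ closed})\le e^{O(r/u)}\prod_{k\le r}(1-\nu_k).$$

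Cut the sequence into $r/b$ consecutive blocks. By monotonicity, each block satisfies (4), and each ratio $\mu_B(\mathbf 0)/\nu(\mathbf 0)$ is at least 1. By positive association, the product of these ratios is at most $e^{O(r/u)}$. Their logarithms thus have average $O(b/u)=O(u)$, and Markov's inequality completes the proof. ∎

The algorithm cannot tell which blocks are good. It will try all of them and take a median.

### 5.3 A short positive sum for one block

**Lemma 12.** *For each block of Lemma 11, we can compute in time $\exp(O((m/u)\log m))$ a list of $e^{O(u)}$ assignments $x$ to the block, with weights $c_x>0$. If the block is good, then for some $\delta=O(e^{-2u})$,*
$$\Bigl|\sum_xc_xZ(\sigma,x)-Z(\sigma)\Bigr|\le\delta Z(\sigma),\qquad \sum_xc_x\Phi(\sigma,x)\le(1+\delta)\Phi(\sigma).$$

*Proof.* Put $\Lambda'=e^{2u}\Lambda$ and $\kappa=e^{-2u}/\Lambda'$. For every $x\in\{0,1\}^b$, use Lemma 4 to compute an approximation $g(x)$ to $\Phi(\sigma,x)/(\nu(x)\Phi(\sigma))$ with relative error $e^{-2u}$. Then $\mathbb E_\nu g\le1+e^{-2u}$. Call $x$ *light* if $g(x)\le\Lambda'$, and *heavy* otherwise.

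Consider the test functions
$$\mathbf 1_{\rm heavy},\qquad g\,\mathbf 1_{\rm light}/\Lambda',\qquad \phi_F/\phi_F(\mathbf 0)\ \text{ for all admissible }F .$$
By Lemma 9, they take values in $[0,1]$. Center them at their $\nu$-means and apply Lemma 5, finding each required point by exhaustive search. This gives a list $\Omega$ of $e^{O(u)}$ points on which every test has average within $\kappa$ of its $\nu$-mean. Keep the light entries of $\Omega$, with weights $c_x=1/(|\Omega|\nu(x))$.

The bound for $\Phi$ follows from the second test, since $\kappa\Lambda'=e^{-2u}$.

For the bound on $Z$, Proposition 7 applies by Lemma 10, and gives
$$\frac{Z(\sigma,x)}{\nu(x)Z(\sigma)}=\frac{\mu_B(x)}{\nu(x)}=\mathbb E\,\phi_F(x).$$
We always have $\phi_F\le6^b$. So the maps that are not admissible contribute at most $6^be^{-K/2}\le e^{-2u}$ at each $x$. An admissible map has $\mathbb E_\nu\phi_F=1$, so its average over $\Omega$ is within $\kappa\phi_F(\mathbf 0)$ of 1. For a good block, $\mathbb E\phi_F(\mathbf 0)\le\Lambda$. Hence the average of $\mu_B/\nu$ over $\Omega$ is $1+O(e^{-2u})$.

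Lemma 9 also gives $\mu_B/\nu\le\Lambda+1$ everywhere. By the first test, the fraction of heavy entries is at most $2/\Lambda'+\kappa$. Removing them changes the average by $O(e^{-2u})$.

The calls to Lemma 4 take time $2^bm^{O(u/h_2)}=\exp(O(u^{855}\log m))$. Listing and evaluating the admissible maps takes time $\exp(O((m/u)\log m))$. ∎

### 5.4 Approximation and running time

*Proof of Theorem 2.* For pinnings extending a root, define $\hat Z(\sigma)$ recursively.

1. If fewer than $m/u$ free edges are unpinned, compute $Z(\sigma)$ exactly.
2. Otherwise, if $\sigma$ is discarded, return 0.
3. Otherwise, compute $\sum_xc_x\hat Z(\sigma,x)$ for each block of Lemma 11, using Lemma 12, and return the median.

The output is
$$\hat Z=\sum_{|P|\le2m/u}\Pr(P)\sum_x\hat Z(P,x).$$

We claim that, if at most $k$ levels of recursion remain,
$$|\hat Z(\sigma)-Z(\sigma)|\le\bigl((1+\delta)^k-1\bigr)Z(\sigma)+2e^{-h_2m}(1+\delta)^k\,\Phi(\sigma). \tag{7}$$
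This is clear in case 1, and follows from Lemma 10 in case 2. In case 3, the weights $c_x$ are positive, so the induction hypothesis and Lemma 12 give (7) for the estimate of every good block. A majority of the blocks are good, so the median also satisfies (7).

Sum (7) over the roots with $k=m$, and use (5). The omitted sets $P$ have total probability at most $e^{-m/(3u)}$. The relative error is therefore
$$O\bigl(me^{-2u}+e^{-h_2m}+e^{-m/(3u)}\bigr)\le e^{-u}.$$

There are $\exp(O((m/u)\log m))$ roots. Each recursion has depth at most $m/u^2$ and branching $e^{O(u)}$, so it has $e^{O(m/u)}$ nodes. Each node takes time $\exp(O((m/u)\log m))$. Since $m/u=m^{0.999}$, the theorem follows. ∎

## 6 From sparse instances to all graphs

*Proof of Theorem 1.* Add one vertex, joined to each $v$ by an edge of activity $1/\lambda_v$. This reduces the problem to zero field, up to a known factor. Put $y=\lceil n^{5c}\rceil$ and $J_e=\log\beta_e$.

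**Contracting strongly connected pieces.** Repeatedly split the graph along cuts of $J$-weight less than $y$, until every piece is a single vertex or has minimum cut at least $y$. The edges between pieces have total weight at most $ny$.

A piece has at most $n^{2k}$ cuts of weight at most $k$ times its minimum [KS96]. In the Ising model on that piece alone, two given spins therefore differ with probability at most
$$\sum_{\text{cuts}}e^{-J(\text{cut})}\le\sum_{k\ge1}n^{2k+2}e^{-ky}=O(n^4e^{-y}).$$
By Griffiths' inequality, the same bound holds in the whole graph. Contract all pieces and remove the loops. Up to a known factor, this changes $Z$ by relative error $O(n^5e^{-y})$.

**Sampling the weak edges.** Call an edge *weak* if $\beta_e-1<y^{-6}$. There are $O(ny^7)$ other edges, and the sum of $\beta_e-1$ over weak edges is at most $2ny$. Divide the vertices into $y$ groups of size $O(n/y)$. Divide the weak edges into at most $y^2$ classes according to the groups containing their ends.

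Fix a class. For its edges, let $\zeta_e$ be independent Bernoulli variables with means $y^6(\beta_e-1)$. For each subset $S$ of the two groups, put
$$X_S(\zeta)=\prod_{e\notin\partial S}\frac{1+y^{-6}\zeta_e}{\beta_e},$$
with the product over the class. Then $\mathbb EX_S=1$. For $k=y^2$, each factor has $k$th moment at most $1+k^2y^{-6}(\beta_e-1)$. Hence $\sum_S\mathbb EX_S^k\le e^{O(n/y)}$. Also $\mathbb E\,2^{|\zeta|}\le e^{2ny^7}$.

Given coefficients with $\|a\|_1\le1$, consider
$$\Psi(\zeta)=\sum_Sa_S(X_S-1)+3M\sum_S(X_S/M)^k+3M\,2^{|\zeta|-\ell}.$$
For suitable $M=e^{O(n/y^3)}$ and $\ell=O(ny^7)$, we have $\mathbb E\Psi\le e^{-y}$. The function $\Psi$ is a sum of $e^{O(n/y)}$ products over edges. So the method of conditional expectations finds $\zeta$ with $\Psi(\zeta)\le e^{-y}$ in time $e^{O(n/y)}$.

The first sum in $\Psi$ is at least $-\max(1,\max_SX_S)$. The two penalty terms therefore force $\max_SX_S\le M$ and $|\zeta|\le\ell$. By Lemma 5, we obtain a list of $e^{O(n/y^3)}$ such vectors $\zeta$, on which every $X_S$ has average $1\pm2e^{-y}$.

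Choose one vector from the list of each class. Replace the weak edges by those with $\zeta_e=1$, each with activity $1+y^{-6}$. The average of the resulting partition functions is $Z$ up to relative error $O(y^2e^{-y})$. There are $e^{O(n/y)}$ choices, and each gives a ferromagnet with $O(ny^9)$ edges.

**Normalizing.** Activities multiply in parallel. The numbers $t=(\beta-1)/(\beta+1)$ multiply in series, up to a known factor in $Z$. An edge with $\beta_e>5$ can thus be replaced by $O(J_e)$ parallel edges with activities in $[2,5]$. An edge with $\beta_e<2$ can be replaced by a path of $O(\log y)$ such edges. Finally, replace each vertex by a path of rigid edges, with one vertex for each incident edge.

The result is a sparse instance, whose size we may take to be $m=\Theta(ny^{10})=\Theta(n^{1.0005})$. Apply Theorem 2 to each of these instances. Since $m^{0.999}\log m=O(n/y)$, the total time is $e^{O(n/y)}$ times a polynomial in the input length. The total relative error is $O(n^5e^{-y})+\exp(-m^{0.001})\le e^{-n^c}$. ∎
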